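\documentclass[12pt,fleqn]{amsart}

\usepackage{enumerate}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sub}{\subset}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\con}{\mathfrak c}
\newcommand{\vf}{\varphi}
\newcommand{\lra}{\longrightarrow}
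\newcommand{\wh}{\widehat}
\newcommand{\li}{\ell_\infty}
\newcommand{\lc}{\ell_\infty/c_0}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\baselineskip=17pt

\title[Twisted sums of $c_0$ and operators into $\lc$]{Twisted sums of $c_0$ and operators into $\lc$:\\ A linear lifting theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Twisted sums of $c_0$ and a Banach space $Y$ correspond to operators $Y\to\lc$. We prove that under the Open Colouring Axiom every bounded operator $\li\to\lc$ is the sum of an operator given by a matrix and an operator vanishing on $\li(A)$ for all $A$ in a nonmeager ideal. This extends the rigidity theory of $\cP(\omega)/{\rm fin}$ from homomorphisms to arbitrary bounded linear operators. It follows that, under this axiom, every automorphism of the Banach space $\lc$ is a locally null perturbation of a Fredholm operator on $c_0$, and that $\lc$ contains no isomorphic copy of its own $\li$-sum. In particular, we answer questions of Koszmider and Rodr\'iguez-Porras.
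\end{abstract}

\maketitle

\section{Introduction}

An operator $T:Y\lra\lc$ has a \emph{lifting} if $T=\pi\circ\widetilde T$ for some bounded operator $\widetilde T:Y\lra\li$, where $\pi:\li\lra\lc$ is the quotient map. Every twisted sum of $c_0$ and $Y$, that is, every exact sequence of Banach spaces
\[0\lra c_0\lra Z\lra Y\lra 0,\]
is a pullback of $0\to c_0\to\li\to\lc\to0$ along such an operator $T$, and it splits exactly when $T$ has a lifting. Avil\'es, Marciszewski and Plebanek \cite{AMP} used this correspondence to show that under the continuum hypothesis (CH) every nonseparable $C(K)$ has a nontrivial twisted sum with $c_0$.

Under CH operators into $\lc$ can be built freely by transfinite induction. Forcing axioms are known to exclude such constructions when the maps are multiplicative. Shelah \cite{Sh} proved that, consistently, all automorphisms of $\cP(\omega)/{\rm fin}$ are trivial. Veli\v ckovi\'c \cite{Ve} derived this from Todorcevic's Open Colouring Axiom (OCA) and Martin's axiom (MA). Farah described all homomorphisms into $\cP(\omega)/{\rm fin}$ under the same axioms \cite{Fa00} and proved that under OCA all automorphisms of the Calkin algebra are inner \cite{Fa11}. For Boolean homomorphisms the use of MA was removed in \cite{DFV}.

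The linear theory cannot be a literal copy of the multiplicative one. In ZFC there are operators $\li\lra\lc$ without a lifting, see \cite{CC} and \cite[Section 4]{AMP}, and there are even automorphisms of $\lc$ that are not induced by operators on $\li$, see \cite{KR}. The automorphisms in question differ from the identity by an operator which is \emph{locally null}: every infinite $A\sub\omega$ has an infinite subset $A'$ such that the operator vanishes on $\li(A')/c_0(A')$. Koszmider and Rodr\'iguez-Porras \cite{KR} asked whether forcing axioms rule out everything else.

\begin{problem}\label{i:1}
Is it consistent that every automorphism of the Banach space $\lc$ is induced by an operator on $\li$ modulo a locally null operator? Is it consistent that every isomorphic embedding of $\lc$ into itself is somewhere given by a bijection between two infinite sets?
\end{problem}

They showed that OCA+MA gives such a bijection for automorphisms satisfying an extra hypothesis (`no fountains or no funnels'), and that CH gives counterexamples.

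A second problem concerns subspaces. Under CH the space $\lc$ contains every Banach space of density $\con$, by Parovi\v cenko's theorem, and it is isomorphic to its $\li$-sum \cite{DR}. Brech and Koszmider \cite{BK12,BK14} showed that both statements fail in the Cohen model. Under the Proper Forcing Axiom (PFA), Dow \cite{Do} excluded the copy of $\li(\lc)$ that would come from an extension operator for the closure of a cozero subset of $\omega^\ast$. To our knowledge, the case of arbitrary embeddings has remained open; cf.\ \cite{Ko}.

\begin{problem}\label{i:2}
Does PFA imply that $\li(\lc)$, or at least some Banach space of density $\con$, does not embed isomorphically into $\lc$?
\end{problem}

We solve both problems in the affirmative, using only OCA, which follows from PFA. Our results are as follows.

\begin{description}
\item[Theorem \ref{main}] Under OCA every bounded operator $\li\lra\lc$ is, in a unique way, the sum of a matrix operator and an operator vanishing on $\li(A)$ for all $A$ in a nonmeager ideal. If MA$(\omega_1)$ also holds then this ideal contains all but countably many members of any almost disjoint family.
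\item[Section \ref{op}] Under OCA every twisted sum of $c_0$ and $\li$ splits over $\li(A)$ for nonmeager many $A$. The algebra of operators on $\lc$ has a largest proper ideal, and the quotient is the Calkin algebra of $c_0$. This solves Problem \ref{i:1} and assigns a Fredholm index to each automorphism of $\lc$.
\item[Section \ref{sub}] Under OCA the quotient of $\li$ by an analytic ideal embeds into $\lc$ only in the obvious case. This solves Problem \ref{i:2}. We also determine the locally compact Polish spaces $Y$ for which $C(\beta Y\sm Y)$ is isomorphic to $\lc$, and show that under OCA+MA$(\omega_1)$ the space $\li(\omega_1)$ does not embed into $\lc$.
\end{description}

The known lifting theorems depend on the existence of supports. For a homomorphism $\Phi$ one can recover $\Phi(x\cap a)$ from $\Phi(x)$ by intersecting with $\Phi(a)$, and the theorem of McKenney and Vignati \cite{MV} on linear maps assumes a similar compatibility with coordinates. A general operator has no supports. However, at those coordinates where it almost attains its norm on $\li(a)$, it must almost ignore the complement of $a$. We subtract a nearly best matrix approximation and stabilize the error, in the spirit of James's distortion theorem, so that such coordinates are abundant. OCA and the Kalton--Roberts theorem then produce one matrix which approximates the error on all of them, and a small multiple of this matrix improves the approximation we started with. The colouring in Lemma \ref{loc:1} and the diagonalization in Proposition \ref{mat:2} are adapted from \cite{Ve,Fa00}; the colouring in Section \ref{glob} adapts ideas of \cite{Mo,DFV}.

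Drewnowski and Roberts \cite{DR} used $\li$-sums to prove that $\lc$ is primary under CH. By Corollary \ref{sub:2} their method is unavailable under OCA, and our results do not decide the following.

\begin{problem}
Is $\lc$ primary under OCA?
\end{problem}

\section{Preliminaries}\label{prel}

Scalars are real and operators are bounded and linear. (The complex version of Theorem \ref{main} follows by taking real and imaginary parts.) We identify $l\in\omega$ with $\{0,\ldots,l-1\}$ and a set $x\sub\omega$ with its characteristic function. Thus $\cP(\omega)$ is both a Cantor space and a subset of $\li$. We write $\li(A)$ for the space of those $x\in\li$ that vanish outside $A$. For $x\in\li$, $B\sub\omega$ and an operator $T$ defined on $\li$ we put
\[|\pi x|_B=\limsup_{n\in B}|x(n)|,\qquad \|T\|_A=\big\|T|\li(A)\big\|,\]
where $|\pi x|_B=0$ if $B$ is finite.

\subsection{Category}
If $G\sub\cP(\omega)$ is comeager then there are a partition of $\omega$ into finite intervals $I_j$ and sets $g_j\sub I_j$ such that $G$ contains every $x$ satisfying $x\cap I_j=g_j$ for infinitely many $j$, see \cite[2.2.4]{BJ}.

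Call $\cI\sub\cP(\omega)$ \emph{hereditary} if it is closed under subsets and finite modifications. A hereditary family is \emph{groupwise dense} if, for every sequence of pairwise disjoint finite sets, it contains the union of some subsequence.

\begin{lemma}\label{prel:1}
\begin{enumerate}[(a)]
\item If $G\sub\cP(\omega)$ is comeager then every $x\sub\omega$ can be written, in $\li$, as $y_1-y_2+y_3-y_4$ with $y_i\in G$.
\item A hereditary family is groupwise dense if and only if it is nonmeager.
\item A countable intersection of groupwise dense families is groupwise dense.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $y_2$ be the union of the $g_j$ with $j$ odd and let $y_1$ be the union of $y_2$ and the sets $x\cap I_j$ with $j$ even. Define $y_3,y_4$ symmetrically.

For (b), note that comeager many sets contain infinitely many terms of a given sequence of disjoint finite sets. Conversely, if $\cI$ is meager and the $I_j$ are chosen for its complement, then no union of infinitely many $I_j$ is in $\cI$. For (c), take nested subsequences and diagonalize.
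\end{proof}

\subsection{Matrix operators}
A \emph{matrix} is a bounded sequence $M=(m_n)$ in $\ell_1$; the $m_n$ are its rows. It acts on $\li$ by $Mx=(m_n(x))_n$, and we call $[M]=\pi\circ M$ a \emph{matrix operator}. For $m\in\ell_1$ we write $|m|(A)=\sum_{i\in A}|m(i)|$.

\begin{lemma}\label{prel:2}
If $M$ is a matrix and $\cI$ is groupwise dense then
\[\|[M]\|=\limsup_n\|m_n\|=\sup_{A\in\cI}\|[M]\|_A.\]
In particular, matrix operators form a closed subspace of the space of all operators $\li\lra\lc$.
\end{lemma}

\begin{proof}
Let $r=\limsup\|m_n\|$; clearly $\|[M]\|\le r$. Passing to a subsequence, assume that $\|m_n\|\to r$ and that $m_n\to m\in\ell_1$ coordinatewise. Given $\eta>0$, take a finite $s$ with $|m|(\omega\sm s)<\eta$. Choose inductively $n_0<n_1<\ldots$ and successive finite intervals $s_k$ above $s$ so that $|m_{n_k}|(\omega\sm(s\cup s_k))<2\eta$. For some infinite $J$ the set $A=s\cup\bigcup_{k\in J}s_k$ is in $\cI$. Let $x\in\li(A)$ be the sign of $m$ on $s$ and the sign of $m_{n_k}$ on $s_k$, $k\in J$. Then $\|[M]x\|\ge r-4\eta$.

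Consequently, the space of matrix operators is isometric to the Banach space $\li(\ell_1)/c_0(\ell_1)$.
\end{proof}

Restricting rows to $A$ we get $\|[M]\|_A=\limsup_n|m_n|(A)$. For an operator $T:\li\lra\lc$ and $A\sub\omega$ put
\[d_T(A)=\inf\{\|T-[M]\|_A: M\mbox{ is a matrix}\}.\]
The function $d_T$ is monotone and subadditive. It vanishes on finite sets, so it is invariant under finite modifications.

\begin{definition}
For an operator $S:\li\lra\lc$ let $\cI(S)$ be the ideal of all $A\sub\omega$ with $\|S\|_A=0$. We call $S$ \emph{negligible} if $\cI(S)$ is groupwise dense (so, in particular, contains all finite sets).
\end{definition}

Negligible operators form a linear space, and by Lemma \ref{prel:2} the only negligible matrix operator is $0$.

\subsection{Nearly additive set functions}
We shall use the following theorem of Kalton and Roberts \cite{KaR}.

\begin{theorem}\label{KR}
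Let $s$ be a finite set and let $f:\cP(s)\lra\mathbb R$ satisfy $f(\emptyset)=0$ and $|f(x\cup y)-f(x)-f(y)|\le\delta$ for all disjoint $x,y$. Then there is $m\in\mathbb R^s$ such that $|f(x)-m(x)|\le45\delta$ for every $x\sub s$.
\end{theorem}

\subsection{Axioms and tree-like families}\label{prel:tree}
OCA states that every graph on a separable metrizable space, whose set of edges is open in the square, either has an uncountable clique or is a union of countably many independent sets. It is consistent with ZFC, also together with MA, see \cite{To}.

Given a finite-to-one map $e:\omega\lra2^{<\omega}$, a point $r\in2^\omega$ and a closed $K\sub2^\omega$, put
\[A_r=\{i: e(i)\mbox{ is an initial segment of }r\},\qquad A_K=\bigcup_{r\in K}A_r.\]
If $K$ and $K'$ are disjoint then $A_K\cap A_{K'}$ is finite, by compactness. A family is \emph{tree-like} if, for some $e$, its members are contained in sets $A_r$ with pairwise distinct $r$. The next lemma is due to Veli\v ckovi\'c \cite{Ve}.

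\begin{lemma}[MA$(\omega_1)$]\label{prel:3}
Every uncountable almost disjoint family has an uncountable subfamily whose members can be partitioned as $A=A^0\cup A^1$ so that the sets $A^0$ form a tree-like family, and so do the sets $A^1$.
\end{lemma}

Say that an uncountable $Y\sub2^\omega$ is \emph{divisible} if every closed set with uncountable trace on $Y$ contains uncountably many pairwise disjoint closed sets with uncountable traces on $Y$. The set $2^\omega$ is divisible because it is homeomorphic to its square.

\begin{lemma}[MA$(\omega_1)$]\label{prel:4}
Every $Y\sub2^\omega$ of size $\omega_1$ is divisible.
\end{lemma}

\begin{proof}
By MA$(\omega_1)$, all subsets of $Y$ are relatively $F_\sigma$, and every set of size $\omega_1$ in a Polish space is covered by countably many compact sets. Let $K$ be closed and partition $K\cap Y$ into uncountable sets $Y_\xi$, $\xi<\omega_1$. We choose disjoint compact $K_\xi\sub K$ such that $K_\xi\cap Y$ is an uncountable subset of $Y_\xi$. At stage $\xi$ take a compact $K'\sub K$ with $K'\cap Y$ uncountable and contained in $Y_\xi$. The Polish space $K'\sm\bigcup_{\zeta<\xi}K_\zeta$ contains $K'\cap Y$, so it has a compact subset $K_\xi$ with uncountable trace on $Y$.
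\end{proof}

\section{From continuous maps to matrices}\label{mat}

No additional axioms are used in this section. For a countable set $a$, call $F=(F_n):\cP(a)\lra[-1,1]^\omega$ \emph{finitary} if each $F_n$ depends on finitely many coordinates. It is essential below that a single matrix serves all the members of $\cB$.

\begin{lemma}\label{mat:1}
Let $T:\li\lra\lc$ have norm $\le1$, let $F$ be finitary on $\cP(\omega)$, let $V\sub\cP(\omega)$ be nonempty and open, and let $0<\delta\le5\cdot10^{-5}$. Suppose that $\cB\sub\cP(\omega)$ and that for each $B\in\cB$
\begin{equation}\label{e:com}
|Tz-\pi F(z)|_B\le\delta\quad\mbox{for comeager many }z\in V.
\end{equation}
Then there is a matrix $M$ with rows of norm $\le2$ such that $|Tx-[M]x|_B\le\|x\|/2$ for all $x\in\li$ and $B\in\cB$.
\end{lemma}

\begin{proof}
A \emph{stem} is a pair $p=(l,u)$ such that $u\sub l$ and $\{z:z\cap l=u\}\sub V$. For such $p$ put
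\[f_n^p(x)=F_n(u\cup x)-F_n(u)\qquad(x\sub\omega\sm l).\]
Let $E_p$ be the set of those $n$ for which $|f_n^p(x\cup y)-f_n^p(x)-f_n^p(y)|\le20\delta$ for all disjoint $x,y\sub\omega\sm l$. For $n\in E_p$, Theorem \ref{KR} gives a finitely supported row $m_n^p$, vanishing on $l$, with $|f_n^p(x)-m_n^p(x)|\le900\delta$ for all $x\sub\omega\sm l$. These rows are bounded. We put $m_n^p=0$ for $n\notin E_p$ and get a matrix $M^p$.
\medskip

\noindent{\sc Claim 1.} Every $B\in\cB$ is almost contained in some $E_p$.
\medskip

Consider the compact space, homeomorphic to $4^\omega$, of triples $(z,x,y)$ of pairwise disjoint subsets of $\omega$. The four maps into $\cP(\omega)$ given by $z$, $z\cup x$, $z\cup y$ and $z\cup x\cup y$ are continuous and open. Let $\Omega$ be the nonempty open set on which they all take values in $V$, and put
\[\Delta_n(z,x,y)=F_n(z\cup x\cup y)-F_n(z\cup x)-F_n(z\cup y)+F_n(z).\]
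By (\ref{e:com}) and the linearity of $T$ we have $\limsup_{n\in B}|\Delta_n|\le4\delta$ on a comeager subset of $\Omega$. By the Baire theorem there are $n_0$ and a basic open subset of $\Omega$ on which $|\Delta_n|\le5\delta$ for all $n\in B\sm n_0$. Say that this set consists of the triples with trace $(z_0,x_0,y_0)$ on $l$. Then $p=(l,z_0\cup x_0\cup y_0)$ is a stem. Writing $D(x,y)=\Delta_n(z_0,x_0\cup x,y_0\cup y)$ for disjoint $x,y\sub\omega\sm l$, we have
\[f_n^p(x\cup y)-f_n^p(x)-f_n^p(y)=D(x,y)-D(x,\emptyset)-D(\emptyset,y)+D(\emptyset,\emptyset).\]
Hence $B\sm n_0\sub E_p$.
\medskip

\noindent{\sc Claim 2.} If $p=(l,u)$ is any stem, $B\in\cB$ and $x\in\li(\omega\sm l)$, then $|Tx-[M^p]x|_{B\cap E_p}\le\|x\|/2$.
\medskip

Put $c=\pi F(u)-Tu$. By (\ref{e:com}), $|Tx-[M^p]x-c|_{B\cap E_p}\le901\delta$ for comeager many $x\sub\omega\sm l$. By Lemma \ref{prel:1}(a) we get $|Tx-[M^p]x|_{B\cap E_p}\le3604\delta$ for all $x\sub\omega\sm l$. The unit ball of $\li$ is the closed convex hull of differences of two sets, and $7208\delta\le1/2$, so the claim follows.
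\medskip

Enumerate the stems, and for every $i$ fix $t_i\in\li$ with $\pi t_i=T\{i\}$. If $p=(l,u)$ is the first stem such that $n\in E_p$, let $m_n(i)=t_i(n)$ for $i<l$ and $m_n(i)=m_n^p(i)$ for $i\ge l$. If there is no such stem let $m_n=0$.

Fix $B\in\cB$. By Claim 1, almost all $n\in B$ receive a stem, and only finitely many stems occur. Thus the rows $m_n$, $n\in B$, are bounded and, by Claim 2, they give the required estimate on $B$. Lemma \ref{prel:2}, applied to these rows, yields $\limsup_{n\in B}\|m_n\|\le3/2$. It remains to replace each row of norm $>2$ by $0$.
\end{proof}

\begin{proposition}\label{mat:2}
Let $T:\li\lra\lc$ have norm $\le1$ and let $\delta=10^{-5}$. Let $a\sub\omega$ be the union of pairwise disjoint infinite sets $a_k$, let $F^k$ be finitary maps on $\cP(a)$, and let $\cB_k\sub\cP(\omega)$, $k\in\omega$. Suppose that for every $x\sub a$ and every choice of $B_k\in\cB_k$ there is $k$ such that
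\[|T(x\cap a_k)-\pi F^k(x)|_{B_k}\le\delta.\]
Then there are $k$ and a matrix $M$ with rows of norm $\le2$ such that $|Tx-[M]x|_B\le\|x\|/2$ for all $x\in\li(a_k)$ and $B\in\cB_k$.
\end{proposition}

\begin{proof}
Suppose that the conclusion fails. Write $Z_k=\cP(\bigcup_{i\ge k}a_i)=\cP(a_k)\times Z_{k+1}$. We choose $x_k\sub a_k$, $B_k\in\cB_k$, nonempty clopen sets $V_k\sub Z_k$ and countable families $\cG_k$ of open subsets of $Z_k$, each of which is dense in $V_k$. Start with $V_0=Z_0$ and $\cG_0=\{Z_0\}$.

At stage $k$ a bookkeeping device, specified below, selects one member of $\cG_k$. Take a nonempty clopen rectangle $U\times V$ contained in that member and in $V_k$. By the Kuratowski--Ulam theorem, the set $U'$ of those $x\in U$ for which all sections $G_x$, $G\in\cG_k$, are dense in $V$ is comeager in $U$. Put $F(x,y)=F^k(x_0\cup\ldots\cup x_{k-1}\cup x\cup y)$ and
\[Y(x,B)=\{y\in V:|Tx-\pi F(x,y)|_B\le\delta\}.\]

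\noindent{\sc Claim.} For some $x\in U'$ and $B\in\cB_k$ the set $Y(x,B)$ is not comeager in $V$.
\medskip

Suppose otherwise and fix $B\in\cB_k$. The Borel set
\[\{(x,y,y')\in U\times V\times V:|\pi F(x,y)-\pi F(x,y')|_B\le2\delta\}\]
contains $\{x\}\times Y(x,B)^2$ for $x\in U'$, so it is comeager. Hence for comeager many $(x,y)\in U'\times V$ its section at $(x,y)$ meets $Y(x,B)$, and then $|Tx-\pi F(x,y)|_B\le3\delta$. Lemma \ref{mat:1}, applied on $\bigcup_{i\ge k}a_i$ to the operator $z\mapsto T(z\cdot\chi_{a_k})$, now gives the conclusion of the proposition, contrary to our assumption.
\medskip

Take $x_k$ and $B_k$ as in {\sc Claim}. The set $Y(x_k,B_k)$ is Borel, so it is meager in some nonempty clopen $V_{k+1}\sub V$. Let $\cG_{k+1}$ consist of the sections $G_{x_k}$, $G\in\cG_k$, and of countably many dense open subsets of $V_{k+1}$ whose intersection misses $Y(x_k,B_k)$. The bookkeeping is arranged so that every set put into some $\cG_k$ has one of its iterated sections selected at a later stage.

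Let $x=\bigcup_kx_k$. Since $\{x_k\}\times V_{k+1}\sub V_k$ and these sets are closed, the tail $\bigcup_{i\ge k}x_i$ belongs to $V_k$ for every $k$. By the bookkeeping it then belongs to every member of $\cG_k$. Thus $\bigcup_{i>k}x_i\in V_{k+1}\sm Y(x_k,B_k)$ for all $k$, which contradicts the hypothesis.
\end{proof}

\section{Local liftings under OCA}\label{loc}

Throughout this section $e:\omega\lra2^{<\omega}$ is finite-to-one, $A_r$ and $A_K$ are as in Section \ref{prel:tree}, and $\theta=10^{-6}$.

Let $T:\li\lra\lc$ have norm $\le1$. For every $w$ in the unit ball of $\li$ choose $T_\ast w\in[-1,1]^\omega$ with $\pi T_\ast w=Tw$. The sets
\[B(w,\eta)=\{n:T_\ast w(n)>1-\eta\}\]
will take the place of supports. If $w,y$ are disjointly supported vectors of the unit ball then $\|Tw\pm Ty\|\le1$, and therefore
\begin{equation}\label{e:peak}
|Ty|_{B(w,\eta)}\le\eta.
\end{equation}
For $a\sub\omega$ we write $\cB(a,\eta)=\{B(w,\eta):w\in\li(a),\ \|w\|\le1\}$.

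\begin{lemma}[OCA]\label{loc:1}
Let $\|T\|\le1$ and let $\cK$ be an uncountable family of pairwise disjoint nonempty closed subsets of $2^\omega$. There are $K\in\cK$ and a partition of $\omega$ into finite intervals $I_j$ with the following property. If $a\sub A_K$ is disjoint from infinitely many $I_j$, then there are finitary maps $F^k$, $k\in\omega$, on $\cP(a)$ such that for all $x\sub a$ and $B\in\cB(a,3\theta)$ some $k$ satisfies $|Tx-\pi F^k(x)|_B\le9\theta$.
\end{lemma}

\begin{proof}
Let $\cX$ be the set of all $(K,a,x,B)$ with $K\in\cK$, $x\sub a\sub A_K$ and $B\in\cB(a,3\theta)$. We topologize $\cX$ using the Vietoris topology for $K$ and the product topologies for $a,x,B$ and $T_\ast x$. Join $(K,a,x,B)$ and $(K',a',x',B')$ if
\begin{enumerate}[(i)]
\item $K\neq K'$ and $x\cap a'=x'\cap a$;
\item $|T_\ast x(n)-T_\ast x'(n)|>9\theta$ for some $n\in B\cap B'$.
\end{enumerate}
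This graph is open. Indeed, $K$ and $K'$ lie in disjoint clopen sets $U,U'$, and as long as they do, (i) depends only on the traces of $a,x,a',x'$ on the finite set $A_U\cap A_{U'}$.

Suppose that there is an uncountable clique, and let $z$ be the union of all the sets $x$ occurring in it. By (i), $z\cap a=x$ for each member $(K,a,x,B)$ of the clique, so $|Tz-Tx|_B\le3\theta$ by (\ref{e:peak}). Hence for uncountably many members there is a common $n_0$ such that $|T_\ast z(n)-T_\ast x(n)|\le4\theta$ for $n\in B\sm n_0$. For two of them the values of $T_\ast x$ below $n_0$ differ by at most $\theta$. These two violate (ii).

By OCA, $\cX$ is a union of independent sets $\cX_k$, $k\in\omega$. Take countable dense sets $\cD_k\sub\cX_k$ and some $K\in\cK$ that does not occur in $\bigcup_k\cD_k$. Choose $0=l_0<l_1<\ldots$ so that for $k\le j$ every triple $(a\cap l_j,x\cap l_j,B\cap l_j)$ realized in $\cX_k$ is realized by some $(K',a',x',B')\in\cD_k$ with $A_{K'}\cap A_K\sub l_{j+1}$. Put $I_j=[l_j,l_{j+1})$.

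Let $a\sub A_K$ miss infinitely many $I_j$. Given $k$ and $n$, fix $j\ge k$ with $l_j>n$ and $a\cap I_j=\emptyset$. For $x\sub a$ look for $(K',a',x',B')\in\cD_k$ such that
\[A_{K'}\cap A_K\sub l_{j+1},\quad a'\cap l_j=a\cap l_j,\quad x'\cap l_j=x\cap l_j,\quad n\in B'.\]
Put $F^k_n(x)=T_\ast x'(n)$ for the first such quadruple, and $F_n^k(x)=0$ if there is none. This depends only on $x\cap l_j$.

If $(K,a,x,B)\in\cX_k$ and $n\in B$ then such a quadruple exists. We have $a\cap a'\sub l_j$, so (i) holds. Since $\cX_k$ is independent, $|T_\ast x(n)-F_n^k(x)|\le9\theta$.
\end{proof}

\begin{proposition}[OCA]\label{loc:2}
If $T:\li\lra\lc$ is any operator and $Y\sub2^\omega$ is divisible, then $\inf_{r\in Y}d_T(A_r)=0$.
\end{proposition}

\begin{proof}
Call a closed set $K$ \emph{big} if $K\cap Y$ is uncountable. If the assertion fails then
\[\gamma=\inf\{d_T(A_K):K\mbox{ is big}\}>0.\]
Put $\eta=\theta/20$. Take a big $K_0$ and a matrix $M_0$ with $\|T-[M_0]\|_{A_{K_0}}\le\gamma/(1-\eta)$. Replace $T$ by the operator
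\[x\mapsto(1-\eta)\gamma^{-1}(T-[M_0])(x\cdot\chi_{A_{K_0}}).\]
Now $\|T\|\le1$, while $d_T(A_K)\ge1-\eta$ for every big $K\sub K_0$.

Apply Lemma \ref{loc:1} to an uncountable disjoint family of big subsets of $K_0$, and let $K$ and $I_j$ be as given there.
\medskip

\noindent{\sc Claim 1.} There are pairwise disjoint sets $a_k\sub A_K$, $k\in\omega$, such that $d_T(a_k)\ge1-2\eta$ and $a=\bigcup_ka_k$ misses infinitely many $I_j$.
\medskip

The set $K$ contains infinitely many disjoint big sets. After finite modifications they give pairwise disjoint $C_i\sub A_K$ with $d_T(C_i)\ge1-\eta$. Take an integer $N\ge1/\eta$, and for $t<N$ let $L_t$ be the union of those $I_j$ for which $j\not\equiv t\pmod N$. Since $\sum_t\chi_{L_t}=N-1$, we have
\[(N-1)\,d_T(C_i)\le\sum_{t<N}d_T(C_i\cap L_t).\]
So for each $i$ some $t$ satisfies $d_T(C_i\cap L_t)\ge1-2\eta$, and one $t$ serves for infinitely many $i$. The corresponding sets $C_i\cap L_t$ are as required.
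\medskip

Let $F^k$ be the maps that Lemma \ref{loc:1} provides for $a$.
\medskip

\noindent{\sc Claim 2.} The hypothesis of Proposition \ref{mat:2} holds with $\cB_k=\cB(a_k,\theta)$.
\medskip

Take $x\sub a$ and $B_k=B(w_k,\theta)$, where $w_k$ is in the unit ball of $\li(a_k)$. Let $w$ be the coordinatewise sum of the $w_k$ and put $B=B(w,3\theta)$. By (\ref{e:peak}) we have $|Tw-Tw_k|_{B_k}\le\theta$, so every $B_k$ is almost contained in $B$. Choose $k$ with $|Tx-\pi F^k(x)|_B\le9\theta$. By (\ref{e:peak}) again, $|T(x\sm a_k)|_{B_k}\le\theta$. Hence $|T(x\cap a_k)-\pi F^k(x)|_{B_k}\le10\theta=10^{-5}$.
\medskip

Let $k$ and $M$ be given by Proposition \ref{mat:2}, and put $\lambda=\theta/4$. Take any $w$ in the unit ball of $\li(a_k)$ and let $B=B(w,\theta)\cup B(-w,\theta)$. Then
\[|Tw-\lambda[M]w|_B\le(1-\lambda)|Tw|_B+\lambda|Tw-[M]w|_B\le1-\lambda/2,\]
\[|Tw-\lambda[M]w|_{\omega\sm B}\le1-\theta+2\lambda\le1-\lambda/2.\]
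Thus $d_T(a_k)\le1-\theta/8$. But $d_T(a_k)\ge1-2\eta=1-\theta/10$, a contradiction.
\end{proof}

\section{The lifting theorem}\label{glob}

We now assemble the local approximations into one matrix.

\begin{proposition}[OCA]\label{glob:1}
For every operator $T:\li\lra\lc$ and every rational $\eps>0$ there is a matrix $M$ such that $\|T-[M]\|_A\le12\eps$ for all $A$ in some groupwise dense family.
\end{proposition}

\begin{proof}
The family $\cI=\{A:d_T(A)<\eps\}$ is hereditary. By Proposition \ref{loc:2} with $Y=2^\omega$,
\begin{equation}\label{e:tree}
\mbox{for every finite-to-one }e:\omega\lra2^{<\omega}\mbox{ some }A_r\mbox{ belongs to }\cI.
\end{equation}
Given a sequence of disjoint finite sets, we may choose $e$ so that each $A_r$ contains infinitely many of them. Hence $\cI$ is groupwise dense, and so nonmeager.

For $A\in\cI$ fix a matrix $M^A=(m_n^A)$ such that $\|T-[M^A]\|_A<\eps$, with rows supported by $A$ and of norm $\le\|T\|+\eps$. By Lemma \ref{prel:2},
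\begin{equation}\label{e:coh}
\limsup_n|m_n^A-m_n^{A'}|(A\cap A')<2\eps\qquad(A,A'\in\cI).
\end{equation}
The \emph{fine topology} on $\cI$ is the separable metrizable topology induced by $A\mapsto(A,M^A)\in\cP(\omega)\times(\ell_1)^\omega$. The word `meager' always refers to the usual topology of $\cP(\omega)$.

A \emph{test} is a finitely supported vector $\nu\ge0$ in $\ell_1$ with rational entries and norm $5\eps$. It is a \emph{conflict} for $A,A'\in\cI$ if $\supp\nu\sub A\cap A'$ and, for some $n$,
\[\nu(i)<|m_n^A(i)-m_n^{A'}(i)|\quad\mbox{for all }i\in\supp\nu.\]
For a fixed $\nu$ this is an open condition in the fine topology.
\medskip

\noindent{\sc Claim 1.} There are a nonmeager $\cY_0\sub\cI$ and $N\in\omega$ such that no two members of $\cY_0$ have $N$ disjointly supported conflicts.
\medskip

Choose integers $N_j$ such that $N_j\ge5t2^t$ for all $t<4^{j+1}$. Let $W_j$ be the countable discrete space of all sets of $N_j$ disjointly supported tests, and let $Z=\prod_j(W_j\times2)$. We write $z(j)=(w_j,b_j)$ and $z'(j)=(w_j',b_j')$. Join $(z,A)$ and $(z',A')$ in $Z\times\cI$ if $z\neq z'$ and, for the least $j$ with $z(j)\neq z'(j)$, we have $w_j=w_j'$ and all members of $w_j$ are conflicts for $A,A'$. This graph is open.

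Suppose that $H$ is an uncountable clique. By induction on $j$, within $H$ the set $w_j$ is determined by $\sigma=(b_0,\ldots,b_{j-1})$; call it $w_\sigma$. Enumerate as $(\sigma_t,\rho_t)$, $t\in\omega$, in order of nondecreasing length, all pairs of binary strings of equal length for which $w_{\sigma_t}$ is defined. Then $t<4^{j+1}$ when $\sigma_t$ has length $j$. By the choice of $N_j$ we can pick $\nu_t\in w_{\sigma_t}$ inductively so that
\[\sum_{u<t}|\nu_u|(\supp\nu_t)\le2^{-t}\eps.\]
The sets $s_t=\supp\nu_t\sm\bigcup_{u>t}\supp\nu_u$ are pairwise disjoint, and $|\nu_t|(s_t)\ge4\eps$. Take a finite-to-one $e:\omega\lra2^{<\omega}$ which equals $\rho_t$ on $s_t$, and use (\ref{e:tree}) to find $D=A_r\in\cI$. For each $\sigma$ with $w_\sigma$ defined, $D$ contains some $s_t$ with $\sigma_t=\sigma$. Therefore any distinct $(z,A),(z',A')\in H$ satisfy
\begin{equation}\label{e:conf}
|m_n^A-m_n^{A'}|(A\cap A'\cap D)>4\eps\quad\mbox{for some }n.
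\end{equation}
On the other hand, by (\ref{e:coh}) there is $n_0$ such that uncountably many $(z,A)\in H$ satisfy $|m_n^A-m_n^D|(A\cap D)<2\eps$ for all $n\ge n_0$. As $\ell_1$ is separable, two of them have $\|m_n^A-m_n^{A'}\|<\eps$ for all $n<n_0$. This contradicts (\ref{e:conf}).

By OCA, $Z\times\cI$ is a union of independent sets $\cX_k$. By the Baire theorem, for each $A\in\cI$ there are $k$ and a finite sequence $\tau$ such that $\{z:(z,A)\in\cX_k\}$ is dense in the set of extensions of $\tau$. Let $\cY_0$ be a nonmeager set of $A$'s sharing $k$ and $\tau$, and let $j$ be the length of $\tau$. If some $w\in W_j$ consisted of conflicts for $A,A'\in\cY_0$, we could find $(z,A),(z',A')\in\cX_k$ with $z,z'$ extending $\tau^\frown(w,0)$ and $\tau^\frown(w,1)$, respectively. These points would be joined. So $N=N_j$ is as required.
\medskip

\noindent{\sc Claim 2.} There are nonmeager $\cY,\cY'\sub\cI$ and $l\in\omega$ such that
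\[|m_n^A-m_n^{A'}|(A\cap A'\sm l)\le5\eps\quad\mbox{for all }A\in\cY,\ A'\in\cY',\ n\in\omega.\]

Let $q$ be the largest number for which there are nonmeager $\cY,\cY'\sub\cY_0$ and $q$ disjointly supported tests that are conflicts for every pair in $\cY\times\cY'$. Such $q\ge0$ exists by Claim 1. Let $l$ contain the supports of those tests. The fine topology has a countable base, so after removing meager sets we may assume that all nonempty finely open subsets of $\cY$ and of $\cY'$ are nonmeager. If the inequality failed for some pair, this pair would have a conflict supported above $l$. It would remain a conflict on the product of two fine neighbourhoods, contrary to the maximality of $q$.
\medskip

The sets $\cY$ and $\cY'$ are somewhere dense in $\cP(\omega)$. Increasing $l$, we may therefore assume that each of them contains a superset of $[l,j)$ for every $j$. Take $A_j\in\cY'$ containing $[l,j)$ and let $M$ be the entrywise limit of a subsequence of $M^{A_j}$. By Claim 2, $|m_n^A-m_n|(A\sm l)\le5\eps$ for all $A\in\cY$ and all $n$. Change the first $l$ columns of $M$ so that $[M]=T$ on $\li(l)$. Then
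\[\|T-[M]\|_{A\cup l}\le6\eps\quad\mbox{for all }A\in\cY.\]
In particular $\|T-[M]\|_s\le6\eps$ for every finite $s$. So the hereditary family
\[\{A:\|T-[M]\|_{A\cup s}\le12\eps\mbox{ for every finite }s\}\]
contains $\cY$, and it is groupwise dense by Lemma \ref{prel:1}(b).
\end{proof}

\begin{theorem}[OCA]\label{main}
Every operator $T:\li\lra\lc$ can be written uniquely as
\[T=[M]+S,\]
where $[M]$ is a matrix operator and $S$ is negligible. Moreover, $\|[M]\|\le\|T\|$.

If {\rm MA}$(\omega_1)$ also holds, then $\cI(S)$ contains all but countably many members of every almost disjoint family.
\end{theorem}

\begin{proof}
Apply Proposition \ref{glob:1} with $\eps=2^{-k}$ to get matrices $M^k$ and groupwise dense families $\cI_k$. The family $\cI=\bigcap_k\cI_k$ is groupwise dense by Lemma \ref{prel:1}(c). By Lemma \ref{prel:2},
\[\|[M^k]-[M^j]\|=\sup_{A\in\cI}\|[M^k]-[M^j]\|_A\le12(2^{-k}+2^{-j}),\]
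so the operators $[M^k]$ converge to a matrix operator $[M]$. Then $S=T-[M]$ vanishes on $\li(A)$ for every $A\in\cI$. Uniqueness and the norm estimate also follow from Lemma \ref{prel:2}.

If $d_T(A)=0$ then $x\mapsto S(x\cdot\chi_A)$ is a limit of matrix operators, hence a matrix operator. It is also negligible, so $A\in\cI(S)$. Suppose now that MA$(\omega_1)$ holds and that an uncountable almost disjoint family lies outside $\cI(S)$. Then $d_T$ is positive on its members. By Lemma \ref{prel:3} and subadditivity there are a map $e$, a set $Y\sub2^\omega$ of size $\omega_1$ and $\eps>0$ such that $d_T(A_r)\ge\eps$ for all $r\in Y$. This is impossible by Lemma \ref{prel:4} and Proposition \ref{loc:2}.
\end{proof}

\section{Twisted sums and operators on $\lc$}\label{op}

\begin{corollary}[OCA]\label{op:1}
Let $0\lra c_0\lra Z\overset{q}{\lra}\li\lra0$ be a twisted sum. Then $q$ has a bounded linear right inverse on $\li(A)$ for all $A$ in a nonmeager ideal. Under {\rm MA}$(\omega_1)$ this holds for all but countably many members of any almost disjoint family.
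\end{corollary}

\begin{proof}
Regard $c_0$ as a subspace of $Z$ and extend the inclusion $c_0\sub\li$ to an operator $J:Z\lra\li$. Define $T:\li\lra\lc$ by $Tq=\pi J$ and write $T=[M]+S$. If $A\in\cI(S)$, $x\in\li(A)$ and $qz=x$, then $Jz-Mx\in c_0$. The vector $z-(Jz-Mx)\in Z$ does not depend on the choice of $z$, and it defines the required right inverse.
\end{proof}

We write $\cL(X)$ for the algebra of operators on $X$. An operator $R\in\cL(c_0)$ is given by a matrix $M$ whose columns belong to $c_0$, and it induces an operator $\wh R$ on $\lc$ with $\wh R\pi=[M]$. By Lemma \ref{prel:2}, the norm of $\wh R$ is $\limsup\|m_n\|$, which is the distance from $R$ to the ideal $\cK(c_0)$ of compact operators. We call $S\in\cL(\lc)$ negligible if $S\pi$ is negligible. Negligible operators are clearly locally null. For $A\sub\omega$ let $P_A\in\cL(\lc)$ be the multiplication by $\chi_A$.

\begin{lemma}\label{op:2}
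Let $M$ be a matrix with columns in $c_0$ and put $\vf(s)=\sup_n|m_n|(s)$. Every sequence of pairwise disjoint finite sets has a subsequence $(s_j)$ for which there are pairwise disjoint finite sets $t_j$ such that
\[|m_n|(s_j)\le2^{-j}\quad\mbox{whenever }n\notin t_j.\]
For $A=\bigcup_js_j$ and $x\in\li(A)$ we then have $Mx-\sum_j\chi_{t_j}\cdot M(\chi_{s_j}\cdot x)\in c_0$, and $\|[M]\|_A=\limsup_j\vf(s_j)$.
\end{lemma}

\begin{proof}
The numbers $|m_n|(s_j)$ tend to $0$ in each variable separately, so we can choose the $s_j$ and consecutive intervals $t_j$ by induction. The displayed difference is a sum of vectors from $c_0$ of norms at most $2^{-j}\|x\|$. The formula for the norm follows.
\end{proof}

\begin{theorem}[OCA]\label{op:3}
Every $T\in\cL(\lc)$ has the form $T=\wh R+S$, where $R\in\cL(c_0)$ is unique up to a compact operator and $S$ is negligible. The map
\[\Theta:\cL(\lc)\lra\cL(c_0)/\cK(c_0),\qquad\Theta(T)=R+\cK(c_0),\]
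is a contractive surjective homomorphism. Its kernel consists exactly of those operators through which the identity of $\lc$ does not factor, and so is the largest proper ideal of $\cL(\lc)$.
\end{theorem}

\begin{proof}
Write $T\pi=[M]+S'$ as in Theorem \ref{main}. Both $T\pi$ and $S'$ vanish on $c_0$, so the columns of $M$ are in $c_0$. This gives the decomposition and shows that $\Theta$ is a contractive linear surjection.

To see that $\Theta$ is multiplicative we check that negligible operators form a two-sided ideal. If $S$ is negligible then so is $US$ for any $U$. In view of the decomposition, it remains to treat $S\wh R$. Given a sequence of disjoint finite sets, take $s_j,t_j$ from Lemma \ref{op:2} for the matrix of $R$, and an infinite $J$ with $\bigcup_{j\in J}t_j\in\cI(S\pi)$. Then $\bigcup_{j\in J}s_j\in\cI(S\wh R\pi)$.

The identity is not negligible, so it does not factor through a negligible operator. If $\Theta(T)\neq0$ then $R$ is not compact. By the theorems of Pe\l czy\'nski and Sobczyk, $URV=I$ for some $U,V\in\cL(c_0)$. Then $\wh UT\wh V-I$ is negligible, so $\wh UT\wh VP_A=P_A$ for some infinite $A$. The range of $P_A$ is isometric to $\lc$, so the identity factors through $T$.
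\end{proof}

The next two corollaries answer Problem \ref{i:1}.

\begin{corollary}[OCA]\label{op:4}
Every automorphism $T$ of $\lc$ has the form $\wh R+S$, where $R$ is a Fredholm operator on $c_0$ and $S$ is locally null. The index of $R$ defines a continuous homomorphism from the group of automorphisms of $\lc$ onto $\mathbb Z$. In particular, this group has infinitely many components, and the shift on $\lc$ is not similar to its inverse.
\end{corollary}

\begin{proof}
$\Theta(T)$ is invertible, so $R$ is Fredholm. The two unilateral shifts on $c_0$ have indices $1$ and $-1$, and they induce mutually inverse automorphisms of $\lc$.
\end{proof}

\begin{corollary}[OCA]\label{op:5}
Let $T:\lc\lra\lc$ be an isomorphic embedding. Every infinite subset of $\omega$ contains an infinite set $A$ for which there are $B\sub\omega$, a bijection $h:B\lra A$ and $c\neq0$ such that
\[P_BT\pi x=c\,\pi(x\circ h)\quad\mbox{for all }x\in\li(A),\]
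where $x\circ h$ is extended by $0$ outside $B$.
\end{corollary}

\begin{proof}
Passing to an infinite subset we may assume that $T\pi=[M]$ on $\li(A)$, where $M$ has columns in $c_0$. By Lemma \ref{op:2} we may also assume that $A=\{i_j:j\in\omega\}$, with sets $t_j$ corresponding to $s_j=\{i_j\}$. Since $T$ is injective, $\limsup_j\vf(s_j)>0$. Along a further subsequence there are $n_j\in t_j$ with $m_{n_j}(i_j)\to c\neq0$. Put $h(n_j)=i_j$ and use Lemma \ref{op:2} once more.
\end{proof}

\section{Subspaces of $\lc$}\label{sub}

For a proper ideal $\cJ$ on $\omega$ containing all finite sets, let $c_0(\cJ)$ be the closure of $\bigcup_{A\in\cJ}\li(A)$. Under CH all the spaces $\li/c_0(\cJ)$ embed isometrically into $\lc$.

\begin{theorem}[OCA]\label{sub:1}
If $\cJ$ is analytic, then $\li/c_0(\cJ)$ embeds isomorphically into $\lc$ if and only if $\cJ=\{A:A\cap D\mbox{ is finite}\}$ for some infinite $D\sub\omega$.
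\end{theorem}

\begin{proof}
The condition is clearly sufficient. Conversely, an embedding yields an operator $T:\li\lra\lc$ such that $\|T\|_A=0$ for $A\in\cJ$ and $\|T\|_A\ge1$ for $A\notin\cJ$. Write $T=[M]+S$. By Lemma \ref{prel:2},
\[\|[M]\|_A=\sup\{\|T\|_{A\cap A'}:A'\in\cI(S)\}.\]
If $A\notin\cJ$ then $\{A':A\cap A'\in\cJ\}$ is a proper analytic ideal containing the finite sets. Such an ideal is meager, so it does not contain $\cI(S)$. It follows that
\begin{equation}\label{e:gap}
\|[M]\|_A=0\ \mbox{ for }A\in\cJ,\qquad\|[M]\|_A\ge1\ \mbox{ for }A\notin\cJ.
\end{equation}
In particular, the columns of $M$ are in $c_0$. Let $\vf$ be as in Lemma \ref{op:2} and put $D=\{i:\vf(\{i\})>1/4\}$. By that lemma and (\ref{e:gap}), no infinite subset of $D$ belongs to $\cJ$.

It remains to check that $E=\omega\sm D\in\cJ$. Otherwise, by (\ref{e:gap}), every tail of $E$ contains a finite set $s$ with $\vf(s)>1/4$. Since $\vf$ is subadditive, a minimal such $s$ has $\vf(s)\le1/2$. Lemma \ref{op:2} then gives a set $A$ with $1/4\le\|[M]\|_A\le1/2$, contrary to (\ref{e:gap}).
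\end{proof}

We obtain the answer to Problem \ref{i:2}.

\begin{corollary}[OCA]\label{sub:2}
The space $\li(\lc)$ does not embed isomorphically into $\lc$. Hence $\lc$ is not universal for Banach spaces of density $\con$, and it is not isomorphic to $\li(X)$ for any Banach space $X$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{sub:1} to the Borel ideal $\cJ$ of subsets of $\omega\times\omega$ with all vertical sections finite; here $\li(\omega\times\omega)/c_0(\cJ)=\li(\lc)$. For the last assertion note that $\li(X)$ is isometric to its own $\li$-sum.
\end{proof}

Since Corollary \ref{sub:2} fails under CH, Theorem \ref{main} is independent of ZFC.

Under CH the remainder $Y^\ast=\beta Y\sm Y$ of any zero-dimensional, locally compact, noncompact Polish space $Y$ is homeomorphic to $\omega^\ast$. Dow and Hart \cite{DH} showed that under OCA this happens only in the obvious case. The same is true of linear isomorphisms.

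\begin{theorem}[OCA]\label{sub:3}
For a locally compact, noncompact Polish space $Y$ the following are equivalent:
\begin{enumerate}[(i)]
\item the set of nonisolated points of $Y$ is compact;
\item $C(Y^\ast)$ is isomorphic to $\lc$;
\item $C(Y^\ast)$ is isomorphic to a complemented subspace of $\lc$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $(i)$ holds then $Y$ is the topological sum of a compact space and $\omega$, which gives $(ii)$. As $(ii)\to(iii)$ is trivial, it remains to prove $(iii)\to(i)$. We identify $\omega$ with $\omega\times\omega$, write $L_j=\{j\}\times\omega$, and put
\[X=\{u\in\lc:P_{L_j}u=0\mbox{ for every }j\}.\]

\noindent{\sc Claim.} $X$ is not isomorphic to a complemented subspace of $\lc$.
\medskip

Suppose that $U:X\lra\lc$ and $V:\lc\lra X$ satisfy $VU=I$. Write $V=\wh R+S$, where $R$ has rows $m_{(j,i)}$. Since $P_{L_j}V=0$, Theorem \ref{op:3} gives $P_{L_j}\wh R=0$, that is, $\lim_i\|m_{(j,i)}\|=0$ for each $j$. Choose $i_j$ with $\|m_{(j,i_j)}\|\le2^{-j}$ and let $B=\{(j,i_j):j\in\omega\}$. Then $P_B\wh R=0$, so $P_BV$ is negligible. The range of $P_B$ lies in $X$, so $P_B=(P_BV)(UP_B)$ is negligible too, which is false.
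\medskip

Suppose that $(i)$ fails. There is a discrete family of relatively compact open sets $O_j$ containing nonisolated points $y_j$. Take distinct points $y_{j,i}\in O_j\sm\{y_j\}$ converging to $y_j$, and continuous $g_{j,i}:Y\lra[0,1]$ with pairwise disjoint supports contained in $O_j\sm\{y_j\}$, such that $g_{j,i}(y_{j,i})=1$. The maps
\[x\mapsto\sum_{j,i}x(j,i)\,g_{j,i},\qquad f\mapsto\big(f(y_{j,i})-f(y_j)\big)_{j,i}\]
induce operators $X\lra C_b(Y)/C_0(Y)\lra X$ whose composition is the identity. Thus $X$ is isomorphic to a complemented subspace of $C(Y^\ast)$, and $(iii)$ fails by {\sc Claim}.
\end{proof}

Our last result uses the second part of Theorem \ref{main}. Recall that $\li(\omega_1)$ has density $\con$ under MA$(\omega_1)$.

\begin{corollary}[OCA+MA$(\omega_1)$]\label{sub:4}
Every operator $U:\li(\omega_1)\lra\lc$ vanishes on all but countably many of the unit vectors $e_\alpha$. In particular, $\li(\omega_1)$ does not embed isomorphically into $\lc$.
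\end{corollary}

\begin{proof}
Take almost disjoint infinite sets $A_\alpha\sub\omega$ and nonprincipal ultrafilters $\cU_\alpha\ni A_\alpha$, $\alpha<\omega_1$. Define $Tx=U\big((\lim_{\cU_\alpha}x)_{\alpha<\omega_1}\big)$ and write $T=[M]+S$. For $x\in\li(A_\alpha)$ we have $Tx=(\lim_{\cU_\alpha}x)\cdot Ue_\alpha$, so the operator $x\mapsto T(x\cdot\chi_{A_\alpha})$ is negligible. If $A_\alpha\in\cI(S)$ then it is also a matrix operator, hence zero, and $Ue_\alpha=0$. By Theorem \ref{main} this is so for all but countably many $\alpha$.
\end{proof}

\end{document}
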